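\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\cW{\mathcal W}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cQ{\mathcal Q}
\def\one{\mathbf 1}
\def\wh{\widehat}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}

\title{Quenched invariance principle for the myopic\\ self-avoiding walk in $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the myopic (or `true') self-avoiding walk on $\Z^d$, $d\ge3$, with initial local time profile drawn from the stationary gradient Gibbs measure. Horv\'ath, T\'oth and Vet\H o proved diffusive bounds for a class of rate functions. They proved a central limit theorem for finite dimensional distributions when the odd part of the rate is linear and the even part is a quartic polynomial with small leading coefficient.

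We prove convergence to Brownian motion in path space, for almost every initial profile. The odd part of the rate need only be smooth, non-decreasing and not identically zero, subject to growth conditions. This covers the whole class for which diffusive bounds were known, as well as exponential rates and bounded monotone rates. No sector condition is used. Instead, a decorrelation estimate for local functions and a hole-filling argument in Fourier space give a rate of decay for the resolvent.
\end{abstract}

\section{Introduction and background}

\subsection{Background}

Let $w:\R\to(0,\infty)$ be continuous, with even and odd parts
\[
s(u):=\frac{w(u)+w(-u)}2,\qquad r(u):=\frac{w(u)-w(-u)}2 .
\]
We assume that
\begin{gather}
\label{mono}
r\in C^1(\R),\qquad r'\ge0,\qquad r\not\equiv0,\\
\label{growth}
r'(u)\le Ce^{K|u|}\ \text{ for some }K\ge0,\quad\text{with }K=0\text{ if $r$ is bounded}.
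\end{gather}
Condition \eqref{mono} expresses self-repulsion. Since $s$ is continuous and positive and $s\ge|r|$, it implies $\gamma:=\inf s>0$. We do not require $\inf w>0$. A moment condition, \eqref{moment}, is added below.

The myopic self-avoiding walk (MSAW) $X(t)\in\Z^d$ starts at $0$ and jumps from $x$ to a neighbour $y$ at rate $w(\ell(t,x)-\ell(t,y))$, where
\[
\ell(t,z):=\ell(0,z)+\int_0^t\one_{\{X(v)=z\}}\,\d v .
\]
The model goes back to Amit, Parisi and Peliti \cite{APP}, whose rates are exponential. The predicted behaviour depends on the dimension.
\begin{itemize}
\item[--] For $d=1$ the scale is $t^{2/3}$. See \cite{T95,TW} for limit theorems and the limit process.
\item[--] For $d=2$ the diffusive scale has a logarithmic correction. For related models, see \cite{TV} for superdiffusive bounds and \cite{CG} for a weak coupling limit.
\item[--] For $d\ge3$ the scale is $t^{1/2}$ and the limit is Brownian motion.
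\end{itemize}

The closest earlier work is that of Horv\'ath, T\'oth and Vet\H o \cite{HTV1,HTV2}. For $d\ge3$ they found a stationary law of the profile seen from the walker. In that regime they proved diffusive bounds on the variance, assuming that for some $c,\varepsilon>0$
\begin{equation}
\label{HTV}
\inf w>0,\quad \inf r'>c,\quad s(u)\le Ce^{(c-\varepsilon)u^2/2},\quad
r\text{ entire},\quad\sum_n(2/c)^{n/2}|r^{(n)}(0)|<\infty .
\end{equation}
Their central limit theorem concerns finite dimensional distributions. It requires $r(u)=u$ and a quartic $s$ with small leading coefficient, because it rests on the graded sector condition in a Gaussian space. The later relaxed sector condition \cite{HTV3} led to limit theorems for walks in divergence-free environments \cite{KT,T18,T26}, but there the walker does not alter the environment. We know of no later limit theorem for the MSAW on $\Z^d$, $d\ge3$.

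Here we remove these restrictions on $w$, and we obtain a functional limit theorem for almost every initial profile.

\subsection{Formal setup and results}

Throughout, $d\ge3$. Let $\Omega$ be the space of functions $\omega:\Z^d\to\R$ modulo additive constants, and let $\tau_z\omega(x):=\omega(x+z)$. Edges $b=(x,x+e_l)$ are oriented in the positive coordinate directions. We write $\nabla_bh:=h(x+e_l)-h(x)$ and $\xi_b:=\nabla_b\omega$. The profile seen from the walker, $\eta_t:=\tau_{X(t)}\ell(t,\cdot)$, is a Markov process on $\Omega$.

The potential $V(u):=2\int_0^ur(v)\,\d v$ is even and convex, and grows at least linearly. Let $\cX$ be the space of real functions on the torus $(\Z/N\Z)^d$ modulo constants, and let $\pi_N$ be the probability measure on $\cX$ with density proportional to
\[
e^{-H(\omega)},\qquad H(\omega):=\sum_bV(\xi_b).
\]
Viewed as laws of periodic configurations, the $\pi_N$ are tight by \eqref{dom} below. We fix a weak limit point $\pi$ as $N\to\infty$. It is invariant under shifts, lattice symmetries and $\omega\mapsto-\omega$. Our last assumption is
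\begin{equation}
\label{moment}
\int w(\xi_b)^3\,\d\pi<\infty .
\end{equation}
We write $\P_\omega,\E_\omega$ for the walk with $\ell(0,\cdot)=\omega$, and $\P,\E$ for their averages over $\pi$.

\begin{proposition}
\label{prop:stat}
Assume \eqref{mono}, \eqref{growth} and \eqref{moment}. Under $\P$ the walk does not explode, and $\eta$ is stationary and ergodic.
\end{proposition}

\begin{theorem}
\label{thm:main}
Let $d\ge3$ and assume \eqref{mono}, \eqref{growth} and \eqref{moment}. There is $\sigma^2\in[2\gamma,\infty)$ such that the following hold.
\begin{enumerate}
\item[(1)] For $\pi$-almost every $\omega$, the law under $\P_\omega$ of $t\mapsto n^{-1/2}X(nt)$ converges, as $n\to\infty$, weakly on $D([0,\infty),\R^d)$ to that of Brownian motion with covariance $\sigma^2I$. Moreover, as $t\to\infty$,
\[
t^{-1/2}\E_\omega X(t)\to0,\qquad t^{-1}\E_\omega\big(X_i(t)X_j(t)\big)\to\sigma^2\delta_{ij}.
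\]
\item[(2)] For $t\ge2$,
\[
\big|t^{-1}\E\big(X_i(t)X_j(t)\big)-\sigma^2\delta_{ij}\big|\le C(\log t)^{-7/8}.
\]
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}

\smallskip\noindent(1) The assumptions hold in each of the following cases, as is checked in Subsection \ref{ss:gibbs}:
\begin{itemize}
\item[--] $w$ satisfies \eqref{HTV};
\item[--] $w$ is $C^1$, non-decreasing and non-constant, and $w'$ is bounded;
\item[--] $w$ is $C^1$, non-decreasing and unbounded, and $w'$ grows at most exponentially, for example $w(u)=e^{\beta u}$ with any $\beta>0$.
\end{itemize}

\noindent(2) We show that $\pi$ is an ergodic gradient Gibbs measure, and its slope is zero by symmetry. By the uniqueness theory of \cite{Sh}, it is therefore the gradient law of the stationary field of \cite{HTV1}. The proofs do not use this. The specification displayed in \cite{HTV1} has $V/2$ in place of $V$; the integration by parts formula used there requires $V$.

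\smallskip\noindent(3) If $\inf r'=0$, we use the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL,BK}, in Lemma \ref{lem:poinc} only. If $\inf r'>0$, in particular under \eqref{HTV} and for exponential rates, it is not needed.

\smallskip\noindent(4) The theorem does not cover the single profile $\ell(0,\cdot)\equiv0$. For that initial condition the conjecture of \cite{APP} remains open.

\medskip
We use the resolvent approach of \cite{KV,T86}. The resolvent $u_\lambda$ of the drift depends essentially on the profile within distance $\lambda^{-1/2}$. In $d\ge3$, decorrelation then bounds its $H_{-1}$ norm in terms of its $L^2$ norm. Inserted in the resolvent identity, this bound improves itself from scale to scale. The iteration is a version of Widman's hole-filling \cite{Wi}, and is close in spirit to \cite{AS}. The idea of deducing a quenched theorem from a rate for the resolvent comes from \cite{MW,DL}.

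Constants $C$ may depend on $d$ and $w$, but never on $N$ or on the scale parameters.

\section{Diffusive bounds}

\subsection{The Gibbs measure}
\label{ss:gibbs}

Write $\E_N$ for expectation under $\pi_N$. By Pr\'ekopa's theorem, the density of $\xi_b$ under $\pi_N$ is $e^{-V}$ times an even log-concave function. The latter factor is non-increasing in $|u|$. Hence, for non-decreasing $\phi\ge0$,
\begin{equation}
\label{dom}
\E_N\,\phi(|\xi_b|)\le\int\phi(|u|)e^{-V(u)}\,\d u\Big/\int e^{-V(u)}\,\d u .
\end{equation}
If $r$ is unbounded, $V$ is superlinear. So in all cases $\xi_b$ and $e^{K|\xi_b|}$ have all moments bounded uniformly in $N$, and so do $V'(\xi_b)$ and $V''(\xi_b)$. This also gives \eqref{moment} in the last two cases of Remark (1).

Under \eqref{HTV}, $r$ is unbounded, $r'(u)\le Ce^{\sqrt{c/2}\,|u|}$ and $V''\ge2c$. The effective resistance across an edge of the torus is at most $1/d$. By \cite[Theorem 5.1]{BL}, the even moments of $\xi_b$ are then at most those of a centred Gaussian of variance $1/(2cd)$. So $e^{a\xi_b^2}$ is $\pi$-integrable for $a<cd$, and \eqref{moment} follows from $w\le2s$.

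For finitely supported $h$ put $H_h(\omega):=\sum_b\big(V(\xi_b+\nabla_bh)-V(\xi_b)\big)$. For $F\ge0$,
\begin{equation}
\label{gibbs}
\int F(\omega+h)e^{-H_h(\omega)}\,\d\pi=\int F\,\d\pi .
\end{equation}
On the torus this is a change of variables. It passes to the limit for continuous compactly supported functions of the gradients in a large box, and then extends to all $F$.

We next recall the duality method of H\"ormander and Helffer--Sj\"ostrand; see \cite{HS,CFM}. Give $\cX$ the scalar product $\langle h,h'\rangle:=\sum_b\nabla_bh\nabla_bh'$, with norm $|h|$, and let $D$ be the corresponding gradient. For a vector field $Z\in C_c^\infty(\cX,\cX)$ put
\[
\partial_Z:=\langle Z,D\,\cdot\,\rangle,\qquad \delta Z:=\partial_ZH-\operatorname{div}Z .
\]
Integration by parts gives $\E_N(F\,\delta Z)=\E_N\partial_ZF$ for $F\in C^1$, and the Bochner identity
\begin{equation}
\label{bochner}
\E_N(\delta Z)^2=\E_N\big(D^2H(Z,Z)+\tr(DZ\,DZ)\big).
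\end{equation}
This identity holds for any $C^2$ function in place of $H$. For a positive definite operator $\Gamma$ on $\cX$, let
\[
\cW_\Gamma:=\{W=\Gamma D\varphi:\ \varphi\in C_c^\infty(\cX),\ \E_N(\delta W)^2\le1\}.
\]
The functions $\delta(\Gamma D\varphi)$ are dense among centred functions in $L^2(\pi_N)$. Indeed, a function $F\in L^2(\pi_N)$ orthogonal to them solves $\operatorname{div}(e^{-H}\Gamma DF)=0$. It is locally in $H^1$ by elliptic regularity, and Caccioppoli's inequality with cut-offs on growing balls gives $DF=0$. Therefore
\begin{equation}
\label{dual}
(\Var_NF)^{1/2}=\sup_{W\in\cW_\Gamma}\E_N(F\,\delta W).
\end{equation}
For $W\in\cW_\Gamma$, \eqref{bochner} gives
\begin{equation}
\label{energy}
\E_N\sum_bV''(\xi_b)(\nabla_bW)^2+\E_N\|\Gamma^{1/2}D^2\varphi\,\Gamma^{1/2}\|_{\rm HS}^2\le1 .
\end{equation}

\begin{lemma}
\label{lem:L6}
For finitely supported $(a_b)$ we have $\big\|\sum_ba_bV'(\xi_b)\big\|_{L^6(\pi)}^2\le C\sum_ba_b^2$.
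\end{lemma}

\begin{proof}
Let $Y$ denote the sum. The function $Y^3$ is odd, hence centred, and
\[
\partial_WY^3=3Y^2\sum_ba_bV''(\xi_b)\nabla_bW .
\]
By \eqref{dual}, \eqref{energy} and the Schwarz and H\"older inequalities,
\[
\E_NY^6\le9\,\E_N\Big(Y^4\sum_ba_b^2V''(\xi_b)\Big)\le C(\E_NY^6)^{2/3}\sum_ba_b^2 .
\]
Divide by $(\E_NY^6)^{2/3}$ and let $N\to\infty$.
\end{proof}

\subsection{Time reversal and the infinitesimal generator}

Let $\cU:=\{e\in\Z^d:|e|=1\}$. For $e\in\cU$ put $w_e(\omega):=w(\omega(0)-\omega(e))$, and define $s_e$ and $r_e$ in the same way. Write $\|\cdot\|_p$ for the norms of $L^p(\pi)$ and $L^p(\P)$, and $(\cdot,\cdot)$ for the scalar product of $L^2(\pi)$. Let
\[
T_xu:=u\circ\tau_x,\qquad\nabla_e:=T_e-I,\qquad\|u\|_+^2:=\frac12\sum_{e\in\cU}\|\nabla_eu\|_2^2 .
\]
The next lemma is the Yaglom reversibility observed in \cite{HTV1}. We prove it at the level of paths.

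\begin{lemma}
\label{lem:rev}
Under $\P$ there is no explosion and $\eta$ is stationary. The right-continuous version of $(-\eta_{t-v},X(t-v)-X(t))_{v\le t}$ has the law of $(\eta_v,X(v))_{v\le t}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a nearest neighbour path on $[0,t]$ with finitely many jumps, with local time $L$ and reversal $\chi^*$. Its density $p_\omega(\chi)$, with respect to Lebesgue measure on the jump times, is the product of the rates of its jumps times
\[
\exp\Big(-\int_0^t\sum_ew\big(\ell(v,\chi(v))-\ell(v,\chi(v)+e)\big)\,\d v\Big).
\]
Run $\chi^*$ from the profile $-(\omega+L)$. Its profile at time $v$ is $-\ell(t-v,\cdot)$. So its jumps have the same rates as those of $\chi$, while $w(u)$ is replaced by $w(-u)$ in the exponent. Since $w(u)-w(-u)=V'(u)$,
\[
p_\omega(\chi)=e^{-H_L(\omega)}\,p_{-(\omega+L)}(\chi^*).
\]
By \eqref{gibbs} and the symmetries of $\pi$, the asserted identity in law holds on the event of no explosion by time $t$. In particular the law of $\eta_t$, restricted to that event, is at most $\pi$. The expected number of jumps before time $t$ and before explosion is thus at most $t\sum_e\|w_e\|_1<\infty$. This excludes explosion, and the lemma follows.
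\end{proof}

The semigroup $P_t$ of $\eta$ is therefore a contraction semigroup on $L^2(\pi)$. It is strongly continuous, as one sees on bounded continuous functions. Let $G$ be its generator, and put $\cQ(u):=-(u,Gu)$ on the domain of $G$.

\begin{lemma}
\label{lem:jump}
For $u\in L^2(\pi)$ and $\theta\in\R^d$,
\[
\varliminf_{t\to0}t^{-1}\E\big(\theta\cdot X(t)+u(\eta_t)-u(\eta_0)\big)^2\ge2\gamma\big(|\theta|^2+\|u\|_+^2\big).
\]
In particular $\cQ(u)\ge\gamma\|u\|_+^2$ on the domain of $G$.
\end{lemma}

\begin{proof}
Keep only the paths with exactly one jump, by $e$ at time $ty$ with $y\in(0,1)$. Their density tends to $w_e(\omega)$. For them $\eta_t=\tau_e(\omega+h)$, where $h$ is supported on $\{0,e\}$ and tends to $0$. By \eqref{gibbs} and Scheff\'e's lemma, the law of $\omega+h$ tends to $\pi$ in total variation. Approximating $u$ by continuous functions, we get $u(\tau_e(\omega+h))\to T_eu(\omega)$ in measure. Fatou's lemma now gives the lower bound
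\[
\sum_e\int w_e(\theta\cdot e+\nabla_eu)^2\,\d\pi=\sum_e\int s_e(\theta\cdot e+\nabla_eu)^2\,\d\pi ,
\]
where the equality comes from pairing $e$ with $-e$ and shifting. Use $s_e\ge\gamma$ and $\int\nabla_eu\,\d\pi=0$. The last claim follows from $\E(u(\eta_t)-u(\eta_0))^2=2(u,u-P_tu)$.
\end{proof}

\subsection{Diffusive bounds}

By symmetry it suffices to study $X_1$. Its drift is $f:=w_{e_1}-w_{-e_1}$, so $X_1(t)-\int_0^tf(\eta_v)\,\d v$ is a martingale.

\begin{lemma}
\label{lem:diff}
We have $|(f,u)|\le C\|u\|_+$ for $u\in L^2(\pi)$, and
\begin{equation}
\label{six}
\Big\|\sup_{v\le t}|X(v)|\Big\|_6\le C\sqrt t\qquad(t\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the Green function of $\Z^d$, normalized by $\sum_e(g(x)-g(x-e))=\one_{\{x=0\}}$. Its gradient is square summable because $d\ge3$. By Lemma \ref{lem:L6}, the series
\[
\Psi_e:=\sum_x\big(g(x)-g(x-e)\big)\,T_x(r_{e_1}-r_{-e_1})
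\]
converges in $L^6(\pi)$. Put $\Phi_e:=(e\cdot e_1)s_e+\Psi_e$. Then
\[
\sum_e\Phi_e=f,\qquad T_e\Phi_{-e}=-\Phi_e .
\]
Hence $(f,u)=-\frac12\sum_e(\Phi_e,\nabla_eu)$, which gives the first claim.

For \eqref{six} we use a forward--backward decomposition, as in \cite{LZ}. Put $\phi_e:=\Phi_e/s_e$. Let $J(v)$ be the sum of $\phi_e(\eta_{v'-})$ over the jumps at times $v'\le v$, where $e$ is the step taken, minus the compensator $\int_0^v\sum_ew_e\phi_e(\eta_{v'})\,\d v'$. Let $J^*$ be the corresponding martingale for $(\eta_{t-v})_{v\le t}$. By Lemma \ref{lem:rev}, this process has jump rates $s_e-r_e$. Since $T_e\phi_{-e}=-\phi_e$, the jump terms cancel in the sum
\[
J(v)+J^*(t)-J^*(t-v)=-2\int_0^vf(\eta_{v'})\,\d v',
\]
valid whenever $v$ is not a jump time.

The rates $s_e\pm r_e$ are at most $2s_e$, and
\[
s_e\phi_e^2\le C(s_e+\Psi_e^2)\in L^3(\pi),\qquad s_e\phi_e^6\le C(s_e+\Psi_e^6)\in L^1(\pi).
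\]
The Burkholder--Rosenthal inequality reads
\[
\E\sup_{v\le t}J(v)^6\le C\,\E\langle J\rangle_t^3+C\,\E\sum_{v\le t}(J(v)-J(v-))^6 .
\]
By stationarity, the right-hand side is at most $C(t^3+t)$. The same bound holds for $J^*$ and for $X_1-\int f$.
\end{proof}

\section{Decorrelation of local functions}

\subsection{A Poincar\'e inequality}

When $\inf r'=0$ we need the following result \cite{BKL,BK}. It is stated there for isotropic measures; the form below follows by a linear change of variables.

\begin{theorem*}[\bf KLS]
There is a universal constant $C_0$ with the following property. For every log-concave probability density on a finite dimensional Euclidean space, with covariance operator $\Sigma$, and for every $\varphi\in C_c^\infty$,
\[
\Var\varphi\le C_0\,\E\langle\Sigma D\varphi,D\varphi\rangle .
\]
\end{theorem*}

To apply it we must bound the covariance of the gradient field. For fluctuation bounds under additional hypotheses on a convex potential, see \cite{BL,MP,Se}.

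\begin{lemma}
\label{lem:poinc}
Uniformly in large $N$, we have $\E_N|W|^2\le C$ for all $W\in\cW_I$.
\end{lemma}

\begin{proof}
If $\inf r'>0$, this is contained in \eqref{energy}.

In general, let $\Sigma$ be the covariance of $\pi_N$ on $\cX$ and $\kappa$ its largest eigenvalue. For $W=\Gamma D\varphi\in\cW_\Gamma$,
\[
\E_N\langle\Gamma^{-1}W,W\rangle=\E_N\langle\Gamma D\varphi,D\varphi\rangle=\E_N(\varphi\,\delta W)\le(\Var_N\varphi)^{1/2}.
\]
Combining this with Theorem KLS, we obtain
\begin{equation}
\label{klsW}
\E_N\langle\Sigma^{-1}W,W\rangle\le C_0\quad(W\in\cW_\Sigma),\qquad
\E_N|W|^2\le C_0\kappa\quad(W\in\cW_I).
\end{equation}
It remains to bound $\kappa$.

By \eqref{dom}, $\tr\Sigma=\sum_b\E_N\xi_b^2\le CN^d$. Since $\Sigma$ commutes with shifts, it has a unit eigenvector $a$ for $\kappa$ that is a multiple of some $\cos(p\cdot x)$. As $\sum_x\cos^2(p\cdot x)\ge N^d/2$, we have $(\nabla_ba)^2\le2N^{-d}$ for every $b$. By \eqref{dual} with $F=\langle a,\omega\rangle$,
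\begin{equation}
\label{kappa}
\sqrt\kappa=\sup_{W\in\cW_\Sigma}\E_N\sum_b\nabla_ba\,\nabla_bW .
\end{equation}

Fix a compact interval $I_0$ of positive length on which $V''>0$. Let $\cF_x$ be generated by the height differences between sites other than $x$. Let $\cG_x\in\cF_x$ be the event that the heights at the neighbours of $x$ differ by at most $A$. By \eqref{dom}, we can fix $A$ so that $\pi_N(\cG_x^c)\le1/(4C_0)$ for all $N$.

The conditional density of the height at $x$ is positive and continuous in all its variables. So there is $M\ge1$, independent of $N$, such that $V''\ge1/M$ on $I_0$ and, for $b=(x,x+e_l)$,
\[
\pi_N(\xi_b\in I_0\mid\cF_x)\ge1/M\quad\text{on }\cG_x .
\]
For such $b$ write
\[
1=g_b+\one_{\cG_x^c}+\zeta_b,\qquad
g_b:=\frac{\one_{\cG_x}\one_{\{\xi_b\in I_0\}}}{\pi_N(\xi_b\in I_0\mid\cF_x)},\qquad
\zeta_b:=\one_{\cG_x}-g_b .
\]
We insert this decomposition in the sum in \eqref{kappa} and estimate the three parts.

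Since $g_b^2\le M^3V''(\xi_b)$, the first part is at most $M^{3/2}$ by \eqref{energy}.

For an edge field $y$, define $\Pi y\in\cX$ by $\langle\Pi y,h\rangle=\sum_by_b\nabla_bh$. The map $\Pi$ is a contraction from $\ell^2$ to $\cX$. For random $y$, \eqref{klsW} gives
\[
\E_N\sum_by_b\nabla_bW\le\big(C_0\,\E_N\langle\Sigma\Pi y,\Pi y\rangle\big)^{1/2}.
\]
For $y_b=\one_{\cG_x^c}\nabla_ba$, the right-hand side is at most $(C_0\kappa/(4C_0))^{1/2}=\sqrt\kappa/2$.

Finally let $y_b=\zeta_b\nabla_ba$. We have $|\zeta_b|\le M$ and $\E_N(\zeta_b\mid\cF_x)=0$. Also $\zeta_{b'}$ is $\cF_x$-measurable unless $b'$ starts at $x$ or at a neighbour of $x$. Thus the matrix $(\E_Ny_by_{b'})$ has a bounded number of non-zero entries in each row, and its norm is at most $CM^2N^{-d}$. Hence
\[
\E_N\langle\Sigma\Pi y,\Pi y\rangle\le CM^2N^{-d}\tr\Sigma\le CM^2 .
\]
Altogether $\sqrt\kappa\le M^{3/2}+\sqrt\kappa/2+CM$, so $\kappa\le C$.
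\end{proof}

\subsection{Spectral measures}

For $u\in L^2(\pi)$, let $\mu_u$ be its spectral measure on $(-\pi,\pi]^d$ for the unitary group $(T_x)$. Thus
\[
\|u\|_+^2=\int\wh D\,\d\mu_u,\qquad\wh D(p):=2\sum_l(1-\cos p_l)\asymp|p|^2 .
\]
Let $B_\rho:=[-\rho,\rho]^d\cap\Z^d$ for integer $\rho\ge1$. We call $u$ \emph{$\rho$-local} if it depends only on the $\xi_b$ with $b\subset B_\rho$. The next estimate requires no smoothness of $u$.

\begin{proposition}
\label{prop:dec}
Let $q>2$, and let $u\in L^q(\pi)$ be centred and $\rho$-local. Then $\mu_u$ has a density bounded by $C_q\rho^d\|u\|_q^2$. Consequently, for all $\varepsilon>0$,
\begin{equation}
\label{dec}
\mu_u(|p|\le\varepsilon)\le C_q(\rho\varepsilon)^3\|u\|_q^2 .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove, for every finitely supported $(a_x)$ and every $\rho$-local $u$, centred or not, that
\begin{equation}
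\label{vardec}
\Var\Big(\sum_xa_xT_xu\Big)\le C_q\rho^d\|u\|_q^2\sum_xa_x^2 .
\end{equation}
This gives the density bound. The bound \eqref{dec} follows from it when $\rho\varepsilon\le1$, and is trivial otherwise. By density in $L^q(\pi)$, we may take $u$ to be a smooth compactly supported function of the gradients in $B_\rho$. It is then enough to prove \eqref{vardec} under $\pi_N$ for large $N$.

Let $W=D\varphi\in\cW_I$. Fix $x$, put $B:=x+B_{2\rho}$ and $|h|_x^2:=\sum_{b\subset B}(\nabla_bh)^2$, and let $\bar h$ be the average of $h$ on $B$. Choose a lattice function $0\le\psi\le1$ equal to $1$ on $x+B_\rho$, vanishing outside $x+B_{2\rho-1}$, and with $|\nabla_b\psi|\le1/\rho$. By the discrete Poincar\'e inequality, the linear map $h\mapsto\psi(h-\bar h)$ on $\cX$ satisfies $|\psi(h-\bar h)|\le C|h|_x$.

Put $Z:=\psi(W-\bar W)$. Denoting by $\partial_j$ the derivatives along an orthonormal basis of $\cX$, we have
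\begin{equation}
\label{Zbounds}
|Z|^2\le C|W|_x^2,\qquad\|DZ\|_{\rm HS}^2\le C\sum_j|\partial_jW|_x^2 .
\end{equation}
The lattice gradients of $Z$ and $W$ agree on $x+B_\rho$. So $\partial_ZT_xu=\partial_WT_xu$, and
\begin{equation}
\label{same}
\E_N(T_xu\,\delta W)=\E_N(T_xu\,\delta Z).
\end{equation}

Since $V''$ may be unbounded, we estimate $\delta Z$ with a weight. Let $\Lambda\ge1$ be the average of $\cosh(dK\xi_b)$ over the edges $b\subset B$. Its moments are bounded uniformly in $\rho$ and $N$. By \eqref{growth}, $\sum_{b\subset B}V''(\xi_b)^{d/2}\le C\rho^d\Lambda$. H\"older's inequality and the Sobolev inequality $\|W-\bar W\|_{\ell^{2d/(d-2)}(B)}\le C|W|_x$ give
\begin{align}
\notag
D^2H(Z,Z)&\le2\sum_{b\subset B}V''(\xi_b)(\nabla_bW)^2+C\rho^{-2}(\rho^d\Lambda)^{2/d}|W|_x^2\\
\label{hess}
&\le2\sum_{b\subset B}V''(\xi_b)(\nabla_bW)^2+C\Lambda|W|_x^2 .
\end{align}
Apply \eqref{bochner} with $H+2\log\Lambda$ in place of $H$:
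\begin{multline*}
\E_N\big(\Lambda^{-2}(\delta Z+2\partial_Z\log\Lambda)^2\big)\\
=\E_N\Big(\Lambda^{-2}\big(D^2H(Z,Z)+2D^2\log\Lambda(Z,Z)+\tr(DZ\,DZ)\big)\Big).
\end{multline*}
Since $|\nabla_bZ|\le|Z|$, we have $|\partial_Z\log\Lambda|\le C|Z|$ and $D^2\log\Lambda(Z,Z)\le C|Z|^2$. Together with \eqref{Zbounds} and \eqref{hess}, this yields $\E_N(\Lambda^{-1}\delta Z)^2\le C\mathcal E_x$, where
\[
\mathcal E_x:=\E_N\Big(\sum_{b\subset B}V''(\xi_b)(\nabla_bW)^2+|W|_x^2+\sum_j|\partial_jW|_x^2\Big).
\]
By \eqref{same} and H\"older's inequality,
\[
|\E_N(T_xu\,\delta W)|\le C\big(\E_N(\Lambda T_xu)^2\big)^{1/2}\mathcal E_x^{1/2}\le C_q\|u\|_{L^q(\pi_N)}\mathcal E_x^{1/2}.
\]
Each edge lies in at most $C\rho^d$ of the boxes $x+B_{2\rho}$. So $\sum_x\mathcal E_x\le C\rho^d$, by \eqref{energy} and Lemma \ref{lem:poinc}. Multiply the last display by $|a_x|$, sum over $x$, and use Schwarz's inequality and \eqref{dual}. This proves \eqref{vardec}.
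\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stat}]
Only ergodicity is left. Centred bounded local functions have no spectral atom at $0$, and they are dense among centred functions. So the shifts are ergodic. By Lemma \ref{lem:jump},
\[
\|u\|_2^2-\|P_1u\|_2^2\ge2\gamma\int_0^1\|P_tu\|_+^2\,\d t
\]
on the domain of $G$, and hence on $L^2(\pi)$. If $P_1u=u$, then $P_tu$ is constant for almost every $t\in(0,1)$, so $u=P_1u$ is constant. Thus even the discrete time chain $(\eta_n)$ is ergodic.
\end{proof}

\section{Decay of the resolvent}

For $k\ge1$ let
\[
\lambda_k:=4^{-k},\qquad u_k:=(\lambda_k-G)^{-1}f,\qquad A_k:=2^{-k}\|u_k\|_2 .
\]
These functions are centred, because $f$ is. By Lemmas \ref{lem:jump} and \ref{lem:diff}, $A_k^2+\gamma\|u_k\|_+^2\le(f,u_k)\le C\|u_k\|_+$. Therefore
\begin{equation}
\label{apriori}
A_k\le C,\qquad\|u_k\|_+\le C .
\end{equation}
The aim of this section is the following quantitative form of the Kipnis--Varadhan conditions.

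\begin{proposition}
\label{prop:res}
For $m'\ge m\ge1$ we have $A_m^2+\cQ(u_{m'}-u_m)\le Cm^{-7/4}$.
\end{proposition}

We first bound the $H_{-1}$ norm of $\lambda_ku_k$ by a power of $A_k$.

\begin{lemma}
\label{lem:low}
For $k\ge1$ and integer $L\ge0$,
\begin{align}
\label{low}
\lambda_k^2\int_{|p|\le2^{-k-L}}\wh D^{-1}\,\d\mu_{u_k}&\le C2^{-L}A_k^{2/5},\\
\label{Hminus}
\lambda_k^2\int\wh D^{-1}\,\d\mu_{u_k}&\le CA_k^{14/15}.
\end{align}
\end{lemma}

\begin{proof}
Write $A:=A_k$, which we may assume positive, and $U:=2^{-k}u_k$. Let $\mathbf t$ be an independent exponential time with mean $4^k$. Since $\E_\omega X_1(t)=\int_0^tP_vf(\omega)\,\d v$, we have $U(\omega)=2^{-k}\E_\omega X_1(\mathbf t)$. By \eqref{six}, the variable $Y:=2^{-k}\sup_{t\le\mathbf t}|X(t)|_\infty$ satisfies $\|Y\|_6\le C$. The function
\[
U_n(\omega):=2^{-k}\E_\omega\big(X_1(\mathbf t);\,Y<2^n\big)
\]
is $2^{k+n}$-local.

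Take $\vartheta:=19/20$ and define $q>2$ by $1/q=\vartheta/2+(1-\vartheta)/6$, so that $6/q-1=2\vartheta$. Then
\[
\|U-U_n\|_q\le\|Y\one_{\{Y\ge2^n\}}\|_q\le C2^{-2\vartheta n},\qquad
\|U\|_q\le\|U\|_2^\vartheta\|U\|_6^{1-\vartheta}\le CA^\vartheta .
\]
Let $n_0\ge0$ be the least integer with $4^{-n_0}\le A$. Then $\|U_{n_0}\|_q\le CA^\vartheta$, and $2^{n_0}\le CA^{-1/2}$ by \eqref{apriori}. Write
\[
U=U_{n_0}+\sum_{n\ge n_0}(U_{n+1}-U_n),
\]
centre each term, and apply \eqref{dec} to it. For $j\ge0$, the triangle inequality gives
\[
\mu_U(|p|\le2^{-k-j})^{1/2}\le C2^{-3j/2}\Big(2^{3n_0/2}A^\vartheta+\sum_{n\ge n_0}2^{(3/2-2\vartheta)n}\Big)\le C2^{-3j/2}A^{1/5}.
\]
In particular there is no atom at $0$.

We have $\lambda_k^2\mu_{u_k}=4^{-k}\mu_U$, and $4^{-k}\wh D^{-1}\le C4^j$ on $\{|p|>2^{-k-j-1}\}$. Summing over the dyadic shells with $j\ge L$ proves \eqref{low}. The frequencies $|p|>2^{-k-L}$ contribute at most $C4^LA^2$ to the integral in \eqref{Hminus}. Now choose the least $L\ge0$ with $2^{-L}\le A^{8/15}$. Both contributions are then at most $CA^{14/15}$.
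\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Fix $m$; no constant below depends on it. For $1\le k\le m$ and $i\ge1$ put
\[
Y_k=Y_{k,m}:=\lambda_k(u_k,u_m),\qquad S_i:=\int_{|p|\le2^{-i}}\wh D\,\d\mu_{u_m}.
\]
The sequence $S_i$ is non-increasing and bounded.

\emph{Step 1: $Y_k$ controls the low frequency energy.} From $-G(u_m-u_k)=\lambda_ku_k-\lambda_mu_m$ we get the standard identity (see \cite{T86,HTV1})
\[
A_k^2+A_m^2+\cQ(u_m-u_k)=(\lambda_k+\lambda_m)(u_k,u_m).
\]
Thus $Y_k\ge0$ and
\begin{equation}
\label{Y}
A_k^2+A_m^2+\cQ(u_m-u_k)\le2Y_k .
\end{equation}
By Lemma \ref{lem:jump} it follows that
\begin{equation}
\label{SY}
S_k\le2\|u_m-u_k\|_+^2+C4^{-k}\|u_k\|_2^2\le CY_k .
\end{equation}

\emph{Step 2: $Y_k$ is controlled by the energy near frequency $2^{-k}$.} Let $L=L(k):=\lceil4\log_2k\rceil$, and take $k$ so large that $L\le k/2$. Split the scalar product defining $Y_k$ with the spectral projections of $(T_x)$, and apply Schwarz's inequality in each of three ranges.
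\begin{itemize}
\item[--] The range $|p|>2^{L-k}$ contributes at most $\lambda_k\|u_k\|_2\cdot C2^{k-L}\|u_m\|_+\le Ck^{-4}$.
\item[--] The range $|p|\le2^{-k-L}$ contributes at most $C2^{-L/2}\|u_m\|_+\le Ck^{-2}$, by \eqref{low}.
\item[--] The remaining range contributes at most $CA_k^{7/15}(S_{k-L}-S_{k+L})^{1/2}$, by \eqref{Hminus}.
\end{itemize}
Using \eqref{Y}, we find $Y_k\le CY_k^{7/30}(S_{k-L}-S_{k+L})^{1/2}+Ck^{-2}$. One of the two terms on the right is at least $Y_k/2$. Hence
\begin{equation}
\label{hole}
Y_k^{23/15}\le C(S_{k-L}-S_{k+L})+Ck^{-3}.
\end{equation}

\emph{Step 3: iteration.} For large $n$ with $2n\le m$, let $\bar Y_n$ be the average of $Y_k$ over $n\le k<2n$. Sum \eqref{hole} over these $k$. Only increments $S_i-S_{i+1}$ with $i\ge n/2$ occur, each at most $C\log n$ times. By Jensen's inequality and \eqref{SY},
\begin{equation}
\label{iter}
\bar Y_n^{23/15}\le C\,\frac{\log n}n\,S_{\lceil n/2\rceil}+Cn^{-3},\qquad S_{2n}\le C\bar Y_n .
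\end{equation}
Suppose that $S_i\le Ci^{-\alpha}$ for all $1\le i\le m$, where $0\le\alpha<15/8$. Then \eqref{iter} gives $\bar Y_n\le Cn^{-\alpha'}$, and $S_i\le Ci^{-\alpha'}$ for $i\le m$, for any $\alpha'<\frac{15}{23}(1+\alpha)$.

The hypothesis holds with $\alpha=0$. The map $\alpha\mapsto\frac{15}{23}(1+\alpha)$ has the attracting fixed point $15/8>7/4$. After a fixed number of iterations we obtain
\[
\frac1n\sum_{k=n}^{2n-1}Y_{k,m}\le Cn^{-7/4}\qquad\text{for all large $n$ and all }m\ge2n .
\]

Now let $m'\ge m$ with $m$ large, and take $n:=\lfloor m/2\rfloor$. Some $k\in[n,2n)$ satisfies $Y_{k,m}+Y_{k,m'}\le Cm^{-7/4}$. Since $\cQ$ is a non-negative quadratic form, the claim follows from \eqref{Y}. For bounded $m$ it follows from \eqref{apriori} and $\cQ(u_k)\le(f,u_k)\le C$.
\end{proof}

\section{Proof of the invariance principle}

\emph{Martingale approximation.} By Dynkin's formula,
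\[
M^k(t):=X_1(t)+u_k(\eta_t)-u_k(\eta_0)-\lambda_k\int_0^tu_k(\eta_v)\,\d v
\]
is a square integrable martingale and an additive functional. Moreover
\[
\E(M^m(t)-M^k(t))^2=2t\,\cQ(u_m-u_k).
\]
By Proposition \ref{prop:res}, $M^k(t)$ converges in $L^2(\P)$ to a martingale additive functional $M_1(t)$, and $\E(M_1(t)-M^k(t))^2\le Ctk^{-7/4}$. For $t\le4^k$ we have $\|X_1(t)-M^k(t)\|_2\le3\cdot2^kA_k$. Treating all coordinates in this way, we obtain an $\R^d$-valued martingale $M$ with
\begin{equation}
\label{approx}
\E|X(t)-M(t)|^2\le C4^kk^{-7/4}\qquad(t\le4^k).
\end{equation}
The covariance of $M(t)$ is linear in $t$. By \eqref{approx} and the lattice symmetries, it equals $\sigma^2tI$ for some $\sigma^2<\infty$. Part (2) of Theorem \ref{thm:main} now follows from \eqref{approx}.

As $t\to0$, the integral term of $M^k(t)$ is $O(t)$ in $L^2(\P)$. So Lemma \ref{lem:jump} gives $\E M^k(1)^2\ge2\gamma$, and hence $\sigma^2\ge2\gamma$.

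\medskip
\emph{The martingale under $\P_\omega$.} For $\pi$-almost every $\omega$, the sequence $(M(n))_{n\ge0}$ is a square integrable $\P_\omega$-martingale. Apply the ergodic theorem for the chain $(\eta_n)$ to the functions
\[
\omega\mapsto\E_\omega\big(M_i(1)M_j(1)\big),\qquad\omega\mapsto\E_\omega\big(|M(1)|^2;\,|M(1)|>R\big),\quad R=1,2,\dots
\]
This gives convergence of the conditional covariances and the conditional Lindeberg condition, $\P_\omega$-almost surely, for almost every $\omega$. By the martingale invariance principle \cite{HH}, $n^{-1/2}M(\lfloor nt\rfloor)$ converges in law under $\P_\omega$ to Brownian motion with covariance $\sigma^2I$. Hopf's ergodic theorem for the operator $P_1$ also gives
\begin{equation}
\label{qcov}
n^{-1}\E_\omega\big(M_i(n)M_j(n)\big)\to\sigma^2\delta_{ij}\qquad\text{for almost every }\omega .
\end{equation}

\emph{The error under $\P_\omega$.} Let $h_k:=\lceil4^kk^{-2/3}\rceil$. Consider the grid of points $t_j:=jh_k$ in $[0,4^k]$; there are at most $2k^{2/3}$ of them. Put
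\[
E_k:=2^{-k}\max_j|X(t_j)-M(t_j)|,\qquad
O_k:=2^{-k}\max_j\sup_{v\le h_k}|X(t_j+v)-X(t_j)| .
\]
By \eqref{approx}, \eqref{six} and stationarity,
\[
\E E_k^2\le Ck^{2/3-7/4}=Ck^{-13/12},\qquad
\E O_k^6\le Ck^{2/3}(h_k/4^k)^3\le Ck^{-4/3}.
\]
Both bounds are summable. Hence $\E_\omega E_k^2\to0$ and $\E_\omega O_k^6\to0$ for almost every $\omega$. Writing $[t]_k:=h_k\lfloor t/h_k\rfloor$, we conclude that
\begin{equation}
\label{qerr}
4^{-k}\,\E_\omega\sup_{t\le4^k}\big|X(t)-M([t]_k)\big|^2\to0\qquad\text{for almost every }\omega .
\end{equation}

Fix a time horizon $T$, and for large $n$ choose $k$ with $4^{k-1}<nT\le4^k$. Then $h_k/n\to0$, so $[nt]_k/n\to t$ uniformly on $[0,T]$. Since Brownian motion is continuous, $n^{-1/2}M([nt]_k)$ has the same limit in law as $n^{-1/2}M(\lfloor nt\rfloor)$. By \eqref{qerr}, so has $n^{-1/2}X(nt)$.

Finally, for $4^{k-1}<t\le4^k$ we have $[t]_k/t\to1$ and $\E_\omega M([t]_k)=0$. The convergence of the first two moments under $\P_\omega$ follows from \eqref{qcov} and \eqref{qerr}. This proves Theorem \ref{thm:main}. \qed

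\end{document}
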